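\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}

\title[Linear relations among isogenous points]{Linear relations among isogenous points on modular elliptic curves}
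\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A modular parametrisation maps an isogeny class in $X_0(N)$ to a set of points on an elliptic curve. By a theorem of Baldi, answering a question of Buium and Poonen, only finitely many of them lie in a subgroup of finite rank~$r$. For every class without complex multiplication we prove that the largest possible number has the exact order $r\log\log r$. The main step is to show that, up to a finite-dimensional space, all linear relations among these points come from identities on modular curves.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $A/\bQ$ be an elliptic curve of conductor~$N$ and let $\phi\colon X_0(N)\to A$ be a modular parametrisation with $\phi(\infty)=0$. Let $E/\bC$ be an elliptic curve without complex multiplication, and let $\cI\subseteq Y_0(N)(\bC)$ be the set of points whose underlying elliptic curve is isogenous to~$E$. Buium and Poonen \cite{BP} proved that a subgroup of~$A$ of finite rank contains the images of only finitely many CM points, and they asked whether the same holds for an isogeny class. Baldi \cite{Baldi} showed that it does; see also Dill \cite{Dill}. The points $\phi(y)$ with $y\in\cI$ are nevertheless not independent. For each prime $\ell\nmid N$ they satisfy the \emph{Hecke relation}
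\begin{equation}
\label{eq:hecke-intro}
\sum_{z\in T_\ell(y)}\phi(z)=a_\ell\,\phi(y),
\end{equation}
where $a_\ell$ is the trace of Frobenius on~$A$. To measure the amount of dependence in a subset $\mathcal S\subseteq\cI$, put
\[ M(\mathcal S,r)\coloneqq\sup_{\Gamma}\,\#\{y\in\mathcal S:\phi(y)\in\Gamma\}, \]
with $\Gamma$ running over the subgroups of $A(\bC)$ of rank at most~$r$. The quantitative form of the question of Buium and Poonen is the following.

\begin{problem}
\label{problem}
Which linear relations hold among the points $\phi(y)$ for $y\in\cI$, and how fast does $M(\cI,r)$ grow?
\end{problem}

In this paper we determine the order of growth, and we determine the relations up to a finite-dimensional space. By a \emph{Hecke orbit} we mean the set of points obtained from one point of~$\cI$ by isogenies of degree prime to~$N$. Let $\gamma$ be Euler's constant and put
\[ \kappa_N\coloneqq e^{\gamma}\prod_{\ell\mid N}\Bigl(1-\frac1\ell\Bigr). \]

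\begin{thm}[= Theorem~\ref{thm:main}]
\label{thm:main-intro}
For every Hecke orbit $\cH\subseteq\cI$ we have
\[ M(\cH,r)\sim\kappa_N\,r\log\log r\qquad(r\to\infty). \]
For the whole isogeny class we have $M(\cI,r)\asymp r\log\log r$ for all sufficiently large~$r$, with implied constants depending only on~$A$.
\end{thm}

To our knowledge, not even a polynomial upper bound was previously available. The known independence results restrict either the primes or the number of points. Harris \cite{Harris} used isogenies of $p$-power degree, for a single prime~$p$, to produce Mordell--Weil groups of growing rank in division towers. Wuthrich \cite{Wuthrich} obtained precise results in the case $E=A$, for the self-points and their $p$-power analogues, by studying the Galois representations which they span. Pila and Tsimerman \cite{PT}, extending \cite{BP} and work of Rosen and Silverman \cite{RS}, describe the relations of any fixed length among special points. In Theorem~\ref{thm:main-intro} both the length and the set of primes are unbounded, and the factor $\log\log r$ comes from using many primes at once.

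The relations are best described by considering all modular parametrisations of~$A$, at all levels, together. They span an infinite-dimensional complex vector space~$\Pi$, defined in \S\ref{sec:representation}. A choice of full level structure on~$E$ gives a point~$x$ at which all of them can be evaluated.

\begin{thm}[= Theorem~\ref{thm:kernel}]
\label{thm:kernel-intro}
The evaluation map $\ev_x\colon\Pi\to A(\bC)\otimes_\bZ\bC$ has finite-dimensional kernel.
\end{thm}

Each point $\phi(y)$ is the value at~$x$ of a translate of~$\phi$ in~$\Pi$. Thus the relations which hold identically among these translates have finite codimension in the space of all relations among the points.

Theorem~\ref{thm:kernel-intro} is a specialisation theorem, and we use the height comparison which underlies the specialisation theorems of Dem'janenko--Manin \cite{Manin} and Silverman \cite{Sil83}. That comparison applies to a fixed finite-dimensional space of maps and to points of large height. Here it is the point which is fixed, while the space has infinite dimension. We use the Galois action to replace an arbitrary relation of level~$n$ by one of a standard shape. The height of the latter is an explicit signed sum of heights of the values of one map of bounded level. These values are taken at points isogenous to~$x$, and the sum has a main term of size roughly $\log n$ which survives the cancellation.

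We do not treat isogeny classes with complex multiplication. For these, $x$ is fixed by non-central elements of $\GL_2(\bA_f)$, which give further relations, and the order of growth of $M(\cI,r)$ remains open. Nor do we treat the arbitrary correspondences between $X_0(N)$ and~$A$ which are allowed in \cite{Baldi}.

\subsection*{Structure of the paper}

In \S\ref{sec:background} we collect the facts about~$\Pi$ and about heights which we take from the literature. In \S\ref{sec:localising} we reduce relations to their standard shape, and in \S\ref{sec:heights} we compute the heights and prove Theorem~\ref{thm:kernel-intro}. The relations which hold in~$\Pi$ itself are analysed in \S\ref{sec:generic}. The two parts are combined in \S\ref{sec:counting} to prove Theorem~\ref{thm:main-intro}.

\section{Background on modular parametrisations}
\label{sec:background}

\subsection{The space of parametrisations}
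\label{sec:representation}

For a compact open subgroup $U\subseteq\GL_2(\widehat\bZ)$, let $X_U$ be the compactified modular curve of level~$U$. It is irreducible over~$\bQ$, though not in general geometrically irreducible. A non-cuspidal point of $\varprojlim X_U$ is an elliptic curve up to isogeny together with a basis of its adelic Tate module, and $\GL_2(\bA_f)$ acts on these points from the right. Let $\Pi_U$ be the group of morphisms $X_U\to A$ over~$\bQ$ which send the cusps to torsion points, and put
\[ \Pi\coloneqq\varinjlim_U\,\Pi_U\otimes_\bZ\bC,\qquad(g\psi)(x')\coloneqq\psi(x'g). \]
Then $\Pi$ is the finite part of the automorphic representation attached to~$A$ \cite[\S3.2]{YZZ}. It is a restricted tensor product $\bigotimes'_\ell\Pi_\ell$ of infinite-dimensional irreducible admissible representations with trivial central character. The conductor exponent of~$\Pi_\ell$ is $c_\ell\coloneqq v_\ell(N)$, and $\phi=\bigotimes_\ell\phi_\ell$ is the new vector.

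Fix a $\widehat\bZ$-basis of the Tate module of~$E$ and let $x$ be the resulting point. As $E$ has no complex multiplication, sending $g$ to the image of $xg$ in $Y_0(N)$ gives a bijection
\begin{equation}
\label{eq:class}
\cI\cong\sideset{}{'}\prod_\ell\cT_\ell,\qquad\cT_\ell\coloneqq\GL_2(\bQ_\ell)/\bQ_\ell^\times U_0(\ell^{c_\ell}).
\end{equation}
Here $U_0(\ell^k)\subseteq\GL_2(\bZ_\ell)$ consists of the matrices which are upper triangular modulo~$\ell^k$. If $y\in\cI$ is represented by~$g$, we write $[y]\coloneqq g\phi\in\Pi$, so that
\begin{equation}
\label{eq:ev}
\ev_x[y]=\phi(y).
\end{equation}
Similarly we write $[y]\in\Pi_\ell$ for $y\in\cT_\ell$. A Hecke orbit is obtained by fixing the coordinates in~\eqref{eq:class} at the primes dividing~$N$. For $\ell\nmid N$, the set $\cT_\ell$ is the vertex set of the $(\ell+1)$-regular Bruhat--Tits tree, and~\eqref{eq:hecke-intro} comes from the identity
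\begin{equation}
\label{eq:hecke}
\sum_{z\text{ adjacent to }y}[z]=a_\ell\,[y]\quad\text{in }\Pi_\ell.
\end{equation}
We will use Hasse's bound $a_\ell^2\leq4\ell$.

\subsection{The local representations}
\label{sec:local}

For $k\geq0$, let $K_\ell(k)$ be the kernel of reduction modulo~$\ell^k$ on $K_\ell\coloneqq\GL_2(\bZ_\ell)$. Let $\epsilon_{\ell,k}$ be the operator which averages over~$K_\ell(k)$. It commutes with~$K_\ell$.

For $k\geq c_\ell$ put $t_{\ell,k}\coloneqq\diag(1,\ell^{k-c_\ell})$. The vector $t_{\ell,k}\phi_\ell$ is fixed by $U_0(\ell^k)$. So for $z\in\bP^1(\bZ/\ell^k)$ we may define
\[ \phi_z\coloneqq\sigma\,t_{\ell,k}\,\phi_\ell,\qquad\text{where $\sigma\in K_\ell$ satisfies $z=\sigma(1:0)$}. \]
By convention $\bP^1(\bZ/1)$ is a point. When we speak of \emph{fibres} in $\bP^1(\bZ/\ell^k)$, we mean those of the reduction to $\bP^1(\bZ/\ell^{k-1})$. They are the orbits of $K_\ell(k-1)$. For $\ell\nmid N$, the set $\bP^1(\bZ/\ell^k)$ is the sphere of radius~$k$ about the standard vertex of~$\cT_\ell$, and $\phi_z=[z]$.

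\begin{prop}[Casselman]
\label{prop:casselman}
For $k>c_\ell$, the space $(\epsilon_{\ell,k}-\epsilon_{\ell,k-1})\Pi_\ell$ is an irreducible representation of~$K_\ell$ of dimension $\#\bP^1(\bZ/\ell^k)-\#\bP^1(\bZ/\ell^{k-1})$. It is spanned by the vectors $\phi_z-\epsilon_{\ell,k-1}\phi_z$ with $z\in\bP^1(\bZ/\ell^k)$.
\end{prop}

\begin{proof}
The first statement is \cite[Theorem~1]{CasK}; for $c_\ell=0$ it is the usual decomposition of an unramified principal series. By \cite{CasAL}, the vectors $t_{\ell,i}\phi_\ell$ with $c_\ell\leq i\leq k$ form a basis of the invariants of $U_0(\ell^k)$. Hence $t_{\ell,k}\phi_\ell$ is not fixed by $U_0(\ell^{k-1})=U_0(\ell^k)K_\ell(k-1)$. The vectors in the second statement are therefore nonzero. As they are permuted by~$K_\ell$, they span.
\end{proof}

We also need the Kirillov model \cite[\S2]{JL}. Let $\chi$ be an additive character of~$\bQ_\ell$ with kernel~$\bZ_\ell$. Then $\Pi_\ell$ can be realised as a space of locally constant functions $w$ on~$\bQ_\ell^\times$, each vanishing for large~$|\xi|$, in such a way that
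\begin{equation}
\label{eq:kirillov}
\left(\begin{pmatrix}a&b\\0&1\end{pmatrix}w\right)(\xi)=\chi(b\xi)\,w(a\xi).
\end{equation}
For $\ell\nmid N$, the function $\phi_\ell$ vanishes outside~$\bZ_\ell$ and is a nonzero constant on~$\bZ_\ell^\times$.

\subsection{Heights}
\label{sec:height-background}

For an algebraic non-cuspidal point $x'$ of $\varprojlim X_U$, let $h(x')$ be the absolute logarithmic Weil height of its $j$-invariant. Let $\hat h$ be the canonical height on~$A$ attached to the divisor~$(0)$, extended to a Hermitian form on $A(\overline\bQ)\otimes\bC$. The following is the height comparison of Dem'janenko and Manin.

\begin{lemma}
\label{lem:comparison}
There is a positive definite Hermitian form $q$ on~$\Pi$ with the following property. If $V\subseteq\Pi$ is finite-dimensional, then for all $\psi\in V$ and all algebraic non-cuspidal~$x'$ we have
\[ \hat h(\psi(x'))=q(\psi)\Bigl(h(x')+O_V\bigl(\sqrt{1+h(x')}\bigr)\Bigr). \]
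\end{lemma}

\begin{proof}
For $\psi\in\Pi_U$ put $q(\psi)\coloneqq\deg\psi/\deg j$, the degrees being taken on a geometric component of~$X_U$. The components are conjugate over~$\bQ$, so the choice does not matter. This is a $\bQ$-valued quadratic form, compatible with change of~$U$, and it vanishes only on torsion elements. It therefore extends to a positive definite Hermitian form on~$\Pi$.

For non-constant~$\psi$, the $\bQ$-divisor $\psi^*(0)-q(\psi)j^*(\infty)$ has degree zero on each component. By N\'eron's estimate \cite[Theorem~B.5.9]{HS}, its height is $O(\sqrt{1+h})$. This proves the formula for a single $\psi\in\Pi_U$. We may enlarge~$V$ so that it has a basis of such elements. Applying the formula to these and to their pairwise sums, and polarising, we obtain it on all of~$V$.
\end{proof}

\begin{prop}[Szpiro--Ullmo]
\label{prop:SU}
Assume that $E$ is defined over~$\overline\bQ$. If $E'$ is linked to~$E$ by a cyclic isogeny of degree~$m$, then
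\[ h(j(E'))=6\log m+O_E(\log\log3m). \]
\end{prop}

\begin{proof}
Since $E$ has no complex multiplication, \cite[Th\'eor\`eme~1.1]{SU} gives for the stable Faltings height
\[ h_{\mathrm{Fal}}(E')=\frac12\log m+O_E\Bigl(1+\sum_{\ell\mid m}\frac{\log\ell}{\ell}\Bigr). \]
The error term is $O_E(\log\log3m)$. Now use $h(j)=12h_{\mathrm{Fal}}+O(\log(2+h(j)))$ from \cite[Proposition~2.1]{Sil86}.
\end{proof}

\section{Localising relations}
\label{sec:localising}

In this section we assume that $E$ is defined over a number field~$F$. Let $\rho\colon\Gal(\overline F/F)\to\GL_2(\widehat\bZ)$ be its Galois representation. The elements of~$\Pi_U$ are defined over~$\bQ$, so
\begin{equation}
\label{eq:equivariance}
\tau(\ev_x\psi)=\ev_x(\rho(\tau)\psi)\qquad\text{for $\tau\in\Gal(\overline F/F)$}.
\end{equation}
By Serre's theorem \cite{Serre}, the image of~$\rho$ is open. Hence it contains a group
\[ G=\prod_\ell G_\ell,\qquad G_\ell=K_\ell(e_\ell), \]
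where $e_\ell\geq c_\ell$ for all~$\ell$ and $e_\ell=0$ for almost all~$\ell$. Put $S\coloneqq\{\ell:e_\ell\geq1\}$ and $n_0\coloneqq\prod_\ell\ell^{e_\ell}$. By~\eqref{eq:equivariance}, the kernel of~$\ev_x$ is stable under~$G$.

\subsection{Decomposing by level}

For $k\geq e_\ell$ define
\[ p_{\ell,k}\coloneqq\begin{cases}\epsilon_{\ell,k}&\text{if $k=e_\ell$},\\ \epsilon_{\ell,k}-\epsilon_{\ell,k-1}&\text{if $k>e_\ell$},\end{cases}\qquad W_{\ell,k}\coloneqq p_{\ell,k}\Pi_\ell. \]
For a positive multiple $n$ of~$n_0$, put $W_n\coloneqq\bigotimes_\ell W_{\ell,v_\ell(n)}$. These spaces are finite-dimensional and their direct sum is~$\Pi$. The projectors $p_{\ell,k}$ involve only averages over subgroups of~$G$, so
\begin{equation}
\label{eq:graded-kernel}
\ker(\ev_x)=\bigoplus_{n_0\mid n}\bigl(\ker(\ev_x)\cap W_n\bigr).
\end{equation}

For $\ell\in S$, let $V_\ell\subseteq\Pi_\ell$ be the span of $W_{\ell,e_\ell}$ and of the vectors
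\[ \begin{pmatrix}1&0\\ \ell^{c_\ell-e_\ell}u&1\end{pmatrix}\phi_\ell,\qquad u\in\bZ_\ell. \]
It is finite-dimensional because $\phi_\ell$ has open stabiliser. Define the finite-dimensional space
\[ V\coloneqq\bigotimes_{\ell\in S}V_\ell\otimes\bigotimes_{\ell\notin S}\bC\phi_\ell\subseteq\Pi. \]

\subsection{Vectors fixed by a stabiliser}

\begin{lemma}
\label{lem:invariants}
Let $k>e_\ell$, let $y=\sigma(1:0)\in\bP^1(\bZ/\ell^k)$ with $\sigma\in K_\ell$, and let $G_{\ell,y}$ be the stabiliser of~$y$ in~$G_\ell$.
\begin{enumerate}
\item If $\ell\notin S$, the $G_{\ell,y}$-invariants of $W_{\ell,k}$ are spanned by $p_{\ell,k}\phi_y$.
\item If $\ell\in S$, they are contained in $\sigma\,t_{\ell,k}V_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $G_\ell$ is normal in~$K_\ell$, we may assume $\sigma=1$. By Proposition~\ref{prop:casselman}, the invariants are spanned by the vectors $p_{\ell,k}\sum_{z\in O}\phi_z$, where $O$ runs over the orbits of~$G_{\ell,y}$. If $O$ is a union of fibres, then the sum is fixed by $K_\ell(k-1)$ and this vector is zero.

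Put $e\coloneqq\max(e_\ell,1)$ and suppose that $z\not\equiv y\bmod\ell^{k-e}$. In a suitable basis of~$\bZ_\ell^2$ we have $y=(1:0)$ and $z=(1:\ell^i)$ with $0\leq i\leq k-1-e$. The matrices $\diag(1,1+u\ell^{k-1-i})$ with $u\in\bZ_\ell$, written in this basis, lie in~$G_{\ell,y}$. They send $z$ to the points $(1:\ell^i+u\ell^{k-1})$, which make up its fibre. So only the orbits of points $z\equiv y\bmod\ell^{k-e}$ can contribute.

If $\ell\notin S$, these points form the fibre of~$y$. It consists of two orbits, namely $\{y\}$ and its complement. For $k=1$ this is the double transitivity of~$K_\ell$, and for $k\geq2$ one uses the matrices $\diag(1,u)$ with $u\in\bZ_\ell^\times$. The two orbits contribute $\pm p_{\ell,k}\phi_y$, which proves~(1).

If $\ell\in S$, the points in question are $z=(1:\ell^{k-e_\ell}u)$ with $u\in\bZ_\ell$, and
\[ \phi_z=\begin{pmatrix}1&0\\ \ell^{k-e_\ell}u&1\end{pmatrix}t_{\ell,k}\,\phi_\ell=t_{\ell,k}\begin{pmatrix}1&0\\ \ell^{c_\ell-e_\ell}u&1\end{pmatrix}\phi_\ell\in t_{\ell,k}V_\ell. \]
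These points form a union of fibres, and $p_{\ell,k}\phi_z$ is $\phi_z$ minus the average over its fibre. Hence $p_{\ell,k}\phi_z\in t_{\ell,k}V_\ell$ as well, which proves~(2).
\end{proof}

\begin{prop}
\label{prop:test-vector}
Let $n=\prod_\ell\ell^{k_\ell}$ be a multiple of~$n_0$, and let $n'$ be its largest divisor prime to~$n_0$. Every nonzero $G$-stable subspace $R\subseteq W_n$ contains a vector of the form
\begin{equation}
\label{eq:test-vector}
w=\Bigl(\prod_{\ell\mid n'}p_{\ell,k_\ell}\Bigr)g\psi,\qquad0\neq\psi\in V,
\end{equation}
where $g_\ell=\sigma_\ell\,t_{\ell,k_\ell}$ with $\sigma_\ell\in K_\ell$ if $k_\ell>e_\ell$, and $g_\ell=1$ otherwise.
\end{prop}

\begin{proof}
If $k_\ell=e_\ell$ then $G_\ell$ acts trivially on $W_{\ell,k_\ell}$. Together with Proposition~\ref{prop:casselman}, this shows that $W_n$ is spanned by vectors each of which is fixed by a group of the form
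\[ \prod_{k_\ell>e_\ell}G_{\ell,y_\ell}\times\prod_{k_\ell=e_\ell}G_\ell. \]
Choose a $G$-equivariant projection $W_n\to R$. It is nonzero on one of these vectors, so $R$ contains a nonzero vector fixed by such a group. The invariants of this group are the tensor product of the local invariants. These are described by Lemma~\ref{lem:invariants} when $k_\ell>e_\ell$. When $k_\ell=e_\ell$ they lie in $V_\ell$ for $\ell\in S$ and equal $\bC\phi_\ell$ for $\ell\notin S$.
\end{proof}

\section{Computing heights}
\label{sec:heights}

We keep the notation of \S\ref{sec:localising} and put $H(w)\coloneqq\hat h(\ev_xw)$ for $w\in\Pi$. This is a positive semidefinite Hermitian form, and we write $\langle\,,\rangle$ for the associated pairing. It is $G$-invariant by~\eqref{eq:equivariance}. In particular, for $\ell\notin S$ all the projectors $\epsilon_{\ell,i}$ are self-adjoint. Our aim is to show that $H$ does not vanish on the vector~\eqref{eq:test-vector} when $n$ is large.

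\subsection{Removing one projector}

\begin{lemma}
\label{lem:recursion}
Let $\ell\notin S$ and $k\geq1$. There are real numbers $\lambda_{\ell,k}(0),\ldots,\lambda_{\ell,k}(k)$ such that for all $\sigma\in K_\ell$ and all $w'\in\bigotimes'_{\ell'\neq\ell}\Pi_{\ell'}$ we have
\[ H(w'\otimes p_{\ell,k}\,\sigma t_{\ell,k}\phi_\ell)=\sum_{j=0}^k\lambda_{\ell,k}(j)\,H(w'\otimes\sigma t_{\ell,k-j}\phi_\ell). \]
They satisfy
\[ \lambda_{\ell,k}(0)=1,\qquad|\lambda_{\ell,k}(j)|\leq9\ell^{-j},\qquad\sum_{j=0}^k\lambda_{\ell,k}(j)\geq\Bigl(1-\frac1\ell\Bigr)^4. \]
\end{lemma}

\begin{proof}
Write $a=a_\ell$ and $\epsilon_i=\epsilon_{\ell,i}$, and put
\[ w_i\coloneqq w'\otimes\sigma t_{\ell,i}\phi_\ell,\qquad H_i\coloneqq H(w_i),\qquad b_i\coloneqq\operatorname{Re}\langle w_i,w_{i-1}\rangle. \]
The elements $\sigma t_{\ell,i}$ trace out a path in~$\cT_\ell$ leading away from the standard vertex. Since $\epsilon_{i-1}$ averages over a fibre, the Hecke relation~\eqref{eq:hecke} gives
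\[ \epsilon_0w_1=\frac{a\,w_0}{\ell+1},\qquad\epsilon_{i-1}w_i=\frac{a\,w_{i-1}-w_{i-2}}{\ell}\quad(i\geq2). \]
We have $\langle w_i,w_{i-1}\rangle=\langle\epsilon_{i-1}w_i,w_{i-1}\rangle$, and therefore
\begin{equation}
\label{eq:b}
b_1=\frac{aH_0}{\ell+1},\qquad b_i=\frac{aH_{i-1}-b_{i-1}}{\ell}\quad(i\geq2).
\end{equation}
The quantity to be computed is $H_k-H(\epsilon_{k-1}w_k)$, which equals
\begin{equation}
\label{eq:new-height}
H_1-\frac{a^2H_0}{(\ell+1)^2}\quad(k=1),\qquad H_k-\frac{a^2H_{k-1}-2a\,b_{k-1}+H_{k-2}}{\ell^2}\quad(k\geq2).
\end{equation}
We define $\lambda_{\ell,k}(j)$ as the coefficient of $H_{k-j}$ after eliminating $b_{k-1}$ by~\eqref{eq:b}.

Clearly $\lambda_{\ell,k}(0)=1$ and $|\lambda_{\ell,k}(1)|\leq a^2/\ell^2\leq4/\ell$. For $j\geq2$, the coefficient of $H_{k-j}$ in $b_{k-1}$ has absolute value at most $|a|\ell^{1-j}$. It contributes at most $2a^2\ell^{-1-j}\leq8\ell^{-j}$ to $|\lambda_{\ell,k}(j)|$, and for $j=2$ there is a further term~$\ell^{-2}$. This proves the upper bound.

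To find the sum of the coefficients, formally set all $H_i$ equal to~$1$. Then~\eqref{eq:b} gives $b_i=a/(\ell+1)$ for all~$i$, and~\eqref{eq:new-height} becomes
\[ 1-\frac{a^2}{(\ell+1)^2}\quad(k=1),\qquad\Bigl(1-\frac1{\ell^2}\Bigr)\Bigl(1-\frac{a^2}{(\ell+1)^2}\Bigr)\quad(k\geq2). \]
By Hasse's bound, both are at least $(\ell-1)^3/(\ell^2(\ell+1))\geq(1-1/\ell)^4$.
\end{proof}

\subsection{The kernel of evaluation}

\begin{thm}
\label{thm:kernel}
Let $E/\bC$ be an elliptic curve without complex multiplication. Then the kernel of $\ev_x\colon\Pi\to A(\bC)\otimes\bC$ is finite-dimensional. It is zero if $j(E)$ is transcendental.
\end{thm}

\begin{proof}
If $j(E)$ is transcendental, then $x$ lies over the generic point of every~$X_U$. So evaluation is injective on every~$\Pi_U$, and hence on~$\Pi$.

Assume now that $E$ is defined over a number field. By~\eqref{eq:graded-kernel} and Proposition~\ref{prop:test-vector}, it suffices to show that $H(w)>0$ for every vector $w$ of the form~\eqref{eq:test-vector}, once $n$ is large enough. All implied constants below are independent of $n$, $g$ and~$\psi$.

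For $d\mid n'$, let $g_d$ be obtained from~$g$ by replacing $t_{\ell,k_\ell}$ with $t_{\ell,k_\ell-v_\ell(d)}$ at each $\ell\mid n'$. Applying Lemma~\ref{lem:recursion} at these primes in turn, we find
\begin{equation}
\label{eq:signed-sum}
H(w)=\sum_{d\mid n'}\lambda(d)\,\hat h(\psi(xg_d)),\qquad\lambda(d)\coloneqq\prod_{\ell\mid n'}\lambda_{\ell,k_\ell}(v_\ell(d)).
\end{equation}
The elliptic curve with invariant $j(xg_d)$ is linked to~$E$ by a cyclic isogeny of degree $m/d$, where
\[ m\coloneqq\prod_{k_\ell>e_\ell}\ell^{k_\ell-c_\ell},\qquad n/n_0\leq m\leq n. \]
As $\psi$ lies in the fixed space~$V$, Lemma~\ref{lem:comparison} and Proposition~\ref{prop:SU} yield
\begin{equation}
\label{eq:single-height}
\hat h(\psi(xg_d))=q(\psi)\Bigl(6\log n+O\bigl(\log d+\sqrt{\log n}\bigr)\Bigr).
\end{equation}

Recall the elementary estimates $\prod_{\ell\mid n}(1-1/\ell)^{-1}\ll\log\log n$ and $\sum_{\ell\mid n}(\log\ell)/\ell\ll\log\log n$. Combined with the bounds of Lemma~\ref{lem:recursion}, they give
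\begin{align*}
\sum_{d\mid n'}\lambda(d)&\geq\prod_{\ell\mid n'}\Bigl(1-\frac1\ell\Bigr)^4\gg(\log\log n)^{-4},\\
\sum_{d\mid n'}|\lambda(d)|&\leq\prod_{\ell\mid n'}\Bigl(1+\frac9{\ell-1}\Bigr)\ll(\log\log n)^9,\\
\sum_{d\mid n'}|\lambda(d)|\log d&\leq\prod_{\ell\mid n'}\Bigl(1+\frac9{\ell-1}\Bigr)\cdot\sum_{\ell\mid n'}\sum_{j\geq1}\frac{9j\log\ell}{\ell^j}\ll(\log\log n)^{10}.
\end{align*}
Substituting~\eqref{eq:single-height} into~\eqref{eq:signed-sum}, we obtain, for some constant $c>0$,
\[ H(w)\geq q(\psi)\Bigl(\frac{c\log n}{(\log\log n)^4}-O\bigl(\sqrt{\log n}\,(\log\log n)^9\bigr)\Bigr). \]
Since $q(\psi)>0$, this is positive for all sufficiently large~$n$.
\end{proof}

The first consequence is a statement about ranks in division fields in which the level need not be a prime power.

\begin{cor}
\label{cor:division-fields}
Let $C\subseteq E$ be cyclic of order~$N$. For $n$ prime to~$N$, the points $\phi(E/D,(C+D)/D)$, with $D$ running over the cyclic subgroups of~$E[n]$, generate a group of rank
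\[ n\prod_{\ell\mid n}\Bigl(1+\frac1\ell\Bigr)-O(1), \]
where the implied constant is independent of~$n$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:casselman}, for $\ell\nmid N$ the vectors $[y]$ with $y$ in the ball of radius~$k$ about the standard vertex span the space $\epsilon_{\ell,k}\Pi_\ell$, which has dimension $\#\bP^1(\bZ/\ell^k)$. Take the tensor product over $\ell\mid n$ and apply~\eqref{eq:ev} and Theorem~\ref{thm:kernel}.
\end{proof}

\section{Analysis of the identical relations}
\label{sec:generic}

For a finite set $B\subseteq\cI$, let $\rk(B)$ be the dimension of the span of the vectors $[y]\in\Pi$ with $y\in B$. In this section we determine how small $\rk(B)$ can be in terms of~$\#B$.

\subsection{Sets of small rank}

\begin{prop}
\label{prop:small-rank}
Let $\cH$ be a Hecke orbit. As $r\to\infty$, there are finite sets $B_r\subseteq\cH$ with
\[ \rk(B_r)\leq r,\qquad\#B_r\geq(\kappa_N-o(1))\,r\log\log r. \]
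\end{prop}

\begin{proof}
Let $\ell\nmid N$ and $k\geq2$. A ball of radius~$k$ in~$\cT_\ell$ has $s_\ell\coloneqq(\ell+1)\ell^{k-1}$ vertices on its boundary and at least $s_\ell(1-\ell^{-k})/(1-\ell^{-1})$ vertices in total. Each interior vertex gives a relation~\eqref{eq:hecke} supported in the ball. These relations are linearly independent, because their outermost terms have pairwise disjoint supports. So the ball spans a subspace of~$\Pi_\ell$ of dimension at most~$s_\ell$.

Put $k\coloneqq\lfloor\log\log r\rfloor$ and $L\coloneqq\log r/(\log\log r)^2$. Let $B\subseteq\cH$ be a product of balls of radius~$k$ at the primes $\ell\leq L$ not dividing~$N$, and of single points at all other primes. Then $\rk(B)\leq s$, where
\[ s\coloneqq\prod_{\ell\leq L,\ \ell\nmid N}s_\ell\leq4^{(k+1)L}=r^{o(1)}. \]
By Mertens' theorem,
\[ \frac{\#B}{s}\geq\frac1{\zeta(k)}\prod_{\ell\leq L,\ \ell\nmid N}\Bigl(1-\frac1\ell\Bigr)^{-1}\sim\kappa_N\log\log r. \]
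Varying the coordinate at one prime larger than $L$ and~$N$, we obtain infinitely many disjoint sets of this kind. Let $B_r$ be the union of $\lfloor r/s\rfloor$ of them.
\end{proof}

\subsection{Leading terms}

For the converse we work in the Kirillov model. The \emph{leading term} of a nonzero $w\in\Pi_\ell$ is its restriction to the largest circle $|\xi|=\ell^m$ on which it does not vanish identically, extended by zero. For $m\in\bZ$ and $u\in\bQ_\ell$ put
\[ \beta(m,u)\coloneqq\begin{pmatrix}\ell^m&0\\0&1\end{pmatrix}\begin{pmatrix}1&u\\0&1\end{pmatrix}. \]
By~\eqref{eq:kirillov} we have
\begin{equation}
\label{eq:beta}
(\beta(m,u)w)(\ell^{-m}\xi)=\chi(u\xi)\,w(\xi).
\end{equation}
Let $Q_\ell\coloneqq\bC^\ell/\bC(1,\ldots,1)$. We call the images of the $\ell$ unit vectors the \emph{standard vectors} of~$Q_\ell$.

\begin{lemma}\leavevmode
\label{lem:leading}
\begin{enumerate}
\item Let $\ell\nmid N$. Then $\cT_\ell$ has a partition into blocks of size~$\ell$ with the following property. The span of the leading terms of the vectors $[y]$ is a direct sum of copies of~$Q_\ell$, one for each block, and the leading terms from a block are the standard vectors of its copy.
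\item Let $\ell\mid N$. Then $\cT_\ell$ is a finite union of subsets, on each of which the family $([y])_y$ is linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vertices of~$\cT_\ell$ are uniquely represented by the $\beta(m,u)$ with $m\in\bZ$ and $u\in\bQ_\ell/\bZ_\ell$. The leading term of $\beta(m,u)\phi_\ell$ is supported on $|\xi|=\ell^m$. By~\eqref{eq:beta}, after rescaling it is the function $\chi(u\xi)$ on~$\bZ_\ell^\times$. A finite sum $\sum_ub_u\chi(u\xi)$ vanishes on~$\bZ_\ell^\times$ if and only if, as a function on~$\bZ_\ell$, it is unchanged by multiplication with $\chi(\xi/\ell)$. This means that $b_{u+1/\ell}=b_u$ for all~$u$. So we may take as blocks the sets on which $m$ is fixed and $u$ runs through a coset of $\ell^{-1}\bZ_\ell/\bZ_\ell$.

(2) The orbit $K_\ell\phi_\ell$ is finite. If $w^\circ$ is the leading term of one of its elements, then $|w^\circ|^2$ is locally constant with compact support in~$\bQ_\ell$. Hence there is an integer~$t$ such that, for all these~$w^\circ$,
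\begin{equation}
\label{eq:fourier}
\int_{\bQ_\ell}\chi(u\xi)\,|w^\circ(\xi)|^2\,d\xi=0\qquad\text{for $u\notin\ell^{-t}\bZ_\ell$}.
\end{equation}
The compact set $\beta(0,\ell^{-t}\bZ_\ell)K_\ell$ is a finite union of cosets $\sigma_iU_0(\ell^{c_\ell})$. Each function $\sigma_i\phi_\ell$ has the same absolute value as an element of $K_\ell\phi_\ell$, so its leading term also satisfies~\eqref{eq:fourier}.

Let $\mathcal U$ be a set of representatives for $\bQ_\ell/\ell^{-t}\bZ_\ell$. By the Iwasawa decomposition, every element of~$\cT_\ell$ is represented by some $\beta(m,u)\sigma_i$ with $m\in\bZ$ and $u\in\mathcal U$. For fixed~$i$, the leading terms of the vectors $\beta(m,u)\sigma_i\phi_\ell$ are pairwise orthogonal in $L^2(\bQ_\ell)$ by~\eqref{eq:beta} and~\eqref{eq:fourier}. So these vectors are linearly independent.
\end{proof}

\subsection{A lower bound for the rank}

\begin{lemma}
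\label{lem:tensor}
Let $0<\theta<1$ and let $\ell_1,\ldots,\ell_s$ be primes. Let $B\subseteq\prod_i\{1,\ldots,\ell_i\}$. The corresponding tensor products of standard vectors span a subspace of $Q_{\ell_1}\otimes\cdots\otimes Q_{\ell_s}$ of dimension at least
\[ (\#B)^\theta\prod_{i=1}^s\min\Bigl(1,\frac{\ell_i-1}{\ell_i^\theta}\Bigr). \]
\end{lemma}

\begin{proof}
We use induction on~$s$, the case $s=0$ being clear. Put $\ell=\ell_s$ and split $B$ according to the last coordinate into slices of sizes $m_1,\ldots,m_\ell$. We may assume that $m_\ell$ is the smallest. Let $Z_j$ be the span of the $j$-th slice in $Z\coloneqq Q_{\ell_1}\otimes\cdots\otimes Q_{\ell_{s-1}}$. The space $Z\otimes Q_\ell$ is the quotient of $Z^\ell$ by the diagonal, so $Z_1\oplus\cdots\oplus Z_{\ell-1}$ injects into it. By the induction hypothesis it is thus enough to prove
\[ m_1^\theta+\cdots+m_{\ell-1}^\theta\geq\min\Bigl(1,\frac{\ell-1}{\ell^\theta}\Bigr)(m_1+\cdots+m_\ell)^\theta. \]
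By homogeneity we may check this on the real simplex defined by $\sum_jm_j=1$ and $m_j\geq m_\ell\geq0$. The left hand side is concave, so its minimum is attained at a vertex. The vertices are the first $\ell-1$ unit vectors, where the value is~$1$, and $(1/\ell,\ldots,1/\ell)$, where it is $(\ell-1)/\ell^\theta$.
\end{proof}

\begin{prop}
\label{prop:large-rank}
Let $B\subseteq\cI$ be a finite set of size~$m$. As $m\to\infty$, we have
\begin{enumerate}
\item $\rk(B)\geq(\kappa_N^{-1}-o(1))\,m/\log\log m$ if $B$ lies in a Hecke orbit;
\item $\rk(B)\gg_Am/\log\log m$ in general.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\delta\coloneqq1/(\log m\log\log m)$ and $\theta\coloneqq1-\delta$. We may assume $\delta\leq1/2$. The factor $(\ell-1)/\ell^\theta=(1-1/\ell)\ell^\delta$ is always at least $1-1/\ell$. It is at least~$1$ when $\ell>1+1/\delta$, since then $\ell^\delta\geq1+\delta>\ell/(\ell-1)$. For distinct primes not dividing~$N$, the product in Lemma~\ref{lem:tensor} is therefore at least
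\[ P\coloneqq\prod_{\ell\leq1+1/\delta,\ \ell\nmid N}\Bigl(1-\frac1\ell\Bigr)\sim\frac1{\kappa_N\log\log m}. \]

We claim that every finite subset $B'$ of a Hecke orbit satisfies
\begin{equation}
\label{eq:rank-bound}
\rk(B')\geq P\cdot(\#B')^\theta.
\end{equation}
Its elements differ only at finitely many primes $\ell_1,\ldots,\ell_s$, none of which divides~$N$. So we may regard the vectors $[y]$ as functions on $\prod_i\bQ_{\ell_i}^\times$. Order the products of circles lexicographically. The restriction of $[y]$ to the largest one on which it is nonzero is the tensor product of the local leading terms, and passing to these restrictions cannot increase the dimension of the span. By Lemma~\ref{lem:leading}\,(1), their span is a direct sum over the products of blocks, and Lemma~\ref{lem:tensor} applies to each summand. As $t\mapsto t^\theta$ is subadditive, we obtain~\eqref{eq:rank-bound}. Since $m^\theta\sim m$, this proves~(1).

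By Lemma~\ref{lem:leading}\,(2), the set $\prod_{\ell\mid N}\cT_\ell$ is a union of $\nu$ subsets, each giving a linearly independent family in $\bigotimes_{\ell\mid N}\Pi_\ell$. Here $\nu$ depends only on~$A$. At least $m/\nu$ elements of~$B$ project to one of these subsets. Sort them into Hecke orbits. The sum of the resulting spans is direct, so~\eqref{eq:rank-bound} and subadditivity give $\rk(B)\geq P\cdot(m/\nu)^\theta$. This proves~(2).
\end{proof}

\section{Counting points in groups of finite rank}
\label{sec:counting}

We can now answer the second part of Problem~\ref{problem}.

\begin{thm}
\label{thm:main}
Let $E/\bC$ be an elliptic curve without complex multiplication. For every Hecke orbit $\cH\subseteq\cI$ we have $M(\cH,r)\sim\kappa_N\,r\log\log r$ as $r\to\infty$. Moreover, $M(\cI,r)\asymp r\log\log r$ for all sufficiently large~$r$, with implied constants depending only on~$A$.
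\end{thm}

\begin{proof}
Let $r_0$ be the dimension of $\ker(\ev_x)$, which is finite by Theorem~\ref{thm:kernel}. By~\eqref{eq:ev}, for every finite $B\subseteq\cI$ the rank of the group generated by $\phi(B)$ lies between $\rk(B)-r_0$ and $\rk(B)$.

For the sets of Proposition~\ref{prop:small-rank}, the group generated by $\phi(B_r)$ thus has rank at most~$r$. Hence
\[ M(\cI,r)\geq M(\cH,r)\geq(\kappa_N-o(1))\,r\log\log r. \]

Conversely, let $\Gamma\subseteq A(\bC)$ have rank at most~$r$, and let $B\subseteq\cI$ be a finite set of size~$m$ with $\phi(B)\subseteq\Gamma$. Then $\rk(B)\leq r+r_0$. We may assume that $r$ is large and $m\geq r$. Proposition~\ref{prop:large-rank}\,(2) gives $m/\log\log m\ll_Ar$. It follows that $\log\log m\sim\log\log r$ and that $m\ll_Ar\log\log r$. If $B\subseteq\cH$, then Proposition~\ref{prop:large-rank}\,(1) gives $m\leq(\kappa_N+o(1))\,r\log\log r$. These bounds hold for all such finite sets~$B$, uniformly in~$\Gamma$, so they hold for $M(\cI,r)$ and $M(\cH,r)$ respectively.
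\end{proof}

\begin{rem}
The sets $B_r$ depend on~$N$ and~$\cH$ but not on~$A$. The Jacobian of the genus two curve $X_0(37)$ is isogenous to a product of two elliptic curves of conductor~$37$, so this curve has $\gg r\log\log r$ points in a subgroup of rank at most~$2r$ of its Jacobian. Thus the factor $\log\log r$ is also visible in the Mordell--Lang problem for curves. There the general upper bounds are exponential in the rank \cite{DGH,YYZ}, and Stoll \cite[\S2]{Stoll} had asked whether a linear bound might hold.
\end{rem}

\end{document}
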